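\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\U{\mathcal U}
\def\CC{\mathcal C}
\def\CP{\C P^2}
\def\CPb{\overline{\C P^2}}
\def\e{\varepsilon}
\def\spinc{Spin$^c$}
\DeclareMathOperator\SW{SW}
\DeclareMathOperator\Hom{Hom}

\title[Negative spheres]{Monopoles, double points and negative spheres in the twice blown--up projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

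\begin{document}
\begin{abstract}
We determine which classes of negative square in $\CP\#2\CPb$ are represented by smoothly embedded spheres. Up to diffeomorphism, they are the classes of sections of rulings and five further classes. More generally, we show that an immersed sphere with $p$ negative double points and square less than $-4p-10$ is homologous to a section. As an application we find the minimal number of double points for an infinite family of classes that contain locally flat spheres. The proof uses an inequality for pairs of Seiberg--Witten basic classes.
\end{abstract}
\maketitle

\section{Isotropic duals and basic classes}\label{sec:first}

\subsection{Introduction}
Let $Y$ be a closed, connected, oriented smooth four--manifold and let $\alpha\in H_2(Y)$. An \emph{isotropic dual} of $\alpha$ is a class $f\in H_2(Y)$ with $f^2=0$ and $f\cdot\alpha=1$. The model is a section of a ruled surface, with $f$ the class of a fiber. The blow--up of any Hirzebruch surface is diffeomorphic to $\CP\#2\CPb$, so sections provide embedded spheres of every negative square in this manifold. We ask which other negative classes contain spheres.

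Suppose that $b^+(Y)=1$ and $b^-(Y)=2$, and consider an immersed sphere of very negative square. (Immersions are smooth, with transverse double points as their only singularities.) We reverse the orientation of $Y$, blow up until the sphere is embedded and has square zero, and perform surgery on it. The result is a manifold $M$ with $b^+=1$ that contains many spheres of square $-2$ and $-3$. We cannot compute the Seiberg--Witten invariants of $M$, but we can describe the vertices and the edges of the convex hull of its basic classes. This is enough for the following result.

\begin{theorem*}[Theorem~\ref{thm:immersed}]
Suppose that $H_1(Y;\Z)=0$, $b^+(Y)=1$ and $b^-(Y)=2$. If $\alpha$ is represented by an immersed sphere with $p$ negative double points, and any number of positive ones, and if
\[\alpha^2<-4p-10,\]
then $\alpha$ has an isotropic dual.
\end{theorem*}

Neither of the constants $4$ and $10$ can be lowered. The statement resembles Hartshorne's theorem \cite{Ha} that a smooth curve of genus $g$ and square greater than $4g+5$ on an algebraic surface is a section of a ruling. Its first consequence is the classification of spheres. We write $H,E_1,E_2$ for the standard basis of $H_2(\CP\#2\CPb)$.

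\begin{theorem*}[Classification of negative spheres, Theorem~\ref{thm:main}]
A class of negative square in $\CP\#2\CPb$ is represented by a smoothly embedded sphere if and only if a diffeomorphism takes it to
\[(k-1)H-kE_1\quad\text{or}\quad (k-1)H-kE_1-E_2\qquad(k\ge1),\]
or to one of the five classes
\[H-E_1-E_2,\quad 2(H-E_1-E_2),\quad 2E_1,\quad 2E_1+2E_2,\quad 3E_1.\]
\end{theorem*}

The second consequence concerns primitive \emph{ordinary} (that is, non-characteristic) classes. These always contain locally flat spheres \cite{LW}.

\begin{theorem*}[On minimal numbers of double points, Theorem~\ref{thm:family}]
Let $k\ge-1$ and $k\equiv\pm1\bmod 8$. The least number of double points of an immersed sphere in the class $kH+4E_1+(k+2)E_2$ is $k+3$.
\end{theorem*}

Spheres of non-negative square in $\CP\#2\CPb$ are understood through the work of Kikuchi \cite{Ki} and B.-H.~Li and T.-J.~Li \cite{LL1}, so Theorem~\ref{thm:main} completes the list of classes of spheres in this manifold. For $S^2\times S^2$ and $\CP\#\CPb$ the negative classes pose no separate problem, because these manifolds have orientation reversing diffeomorphisms; see \cite{Ru}. After a second blow--up this symmetry is lost. Classes of small negative square were treated in \cite{LL2}, and orbits of negative classes in \cite{Do}. Stipsicz and Szab\'o \cite[Section 4]{SS} study $\CP\#2\CPb$ itself. They show that a characteristic sphere of negative square has square $-1$, and they leave the general negative class open. For divisible classes there is Rokhlin's bound \cite{Ro}. We know of no earlier obstruction for primitive ordinary negative classes in this manifold; compare the survey \cite{DL}. The spheres in our list are easy to construct, and what is new is that the list is complete.

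Several of the tools come from earlier work. Blowing up double points, at a cost of $4$ in the square for each positive one, is used by Fintushel and Stern \cite{FS}. Borodzik and Livingston \cite[Section 2.2]{BL} follow it, as we do, by cutting out the resulting surface. Localization on moduli spaces of non-abelian monopoles goes back to Pidstrigach and Tyurin \cite{PT}; see also \cite{FL,OT}. Rank two monopoles with two spinors, and the circle action rotating one of the spinors, are used in the recent preprint \cite{ST} to prove the simple type conjecture for $b^+>1$. We need a statement for $b^+=1$ that involves two possibly different basic classes. We prove it in full, without using the results of \cite{ST}. Our perturbations are modelled on the holonomy perturbations of \cite{Don,Kr}.

The rest of Section~\ref{sec:first} contains background. The inequality for pairs of basic classes is proved in Section~\ref{sec:pairs}, and only its consequence, Proposition~\ref{prop:extremal}, is needed afterwards. In Section~\ref{sec:spheres} we construct $M$ and prove Theorems~\ref{thm:immersed} and~\ref{thm:main}. Section~\ref{sec:examples} contains examples and a comparison with other obstructions.

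\subsection{Seiberg--Witten invariants for $b^+=1$}\label{sec:sw}
Let $M$ be a closed, connected, oriented smooth four--manifold with $H_1(M;\Z)=0$ and $b^+=1$, and let $\sigma$ be its signature. We identify $H_2(M)$ with $H^2(M)$, and \spinc{} structures with characteristic classes $c$. Set
\[d(c)=\frac{c^2-\sigma}{8}-1.\]
The Dirac operator has complex index $d(c)+1$, and the Seiberg--Witten moduli space has expected dimension $2d(c)$.

Fix a metric of volume one and a harmonic self-dual form $\omega$ with $\|\omega\|=1$. Unmarked norms are $L^2$ norms. The \emph{forward cone} is the component of $\{h\in H^2(M;\R):h^2>0\}$ containing $\omega$. Let $W=W^+\oplus W^-$ be a \spinc{} structure with a fixed connection, and let $A$ be a unitary connection on a Hermitian bundle $\E$ of rank one or two. Up to a zeroth order term independent of $A$, we have $D_A^*D_A=\nabla_A^*\nabla_A+\rho(iF_A^+)$ on $W^+\otimes\E$, where $\rho$ takes self-dual forms to traceless Hermitian endomorphisms of $W^+$. Define $\mu(\Phi)\in\Lambda^+\otimes\operatorname{Herm}(\E)$ by $\langle\mu(\Phi),\zeta\rangle=\langle\rho(\zeta)\Phi,\Phi\rangle$. For $r\ge1$ and a smooth self-dual form $\eta$ with $|\eta|\le1$, consider the equations
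\begin{equation}\label{eq:sw}
D_A\Phi=0,\qquad iF_A^+=\mu(\Phi)+(r\omega+\eta)\otimes 1.
\end{equation}
Integrating the Weitzenb\"ock formula and substituting for $\mu(\Phi)$ gives
\begin{equation}\label{eq:energy}
\|\nabla_A\Phi\|^2+\tfrac12\|F_A^+\|^2\le 2\pi r\,c_1(\E)\cdot\omega+C(\|\Phi\|^2+1).
\end{equation}

If $\E=L$ is a line bundle, then \eqref{eq:sw} are the Seiberg--Witten equations for $c=c_1(W^+)+2c_1(L)$. The maximum principle, followed by \eqref{eq:energy}, shows that any solution satisfies
\begin{equation}\label{eq:abelian}
|\Phi|^2\le Cr,\qquad c_1(L)\cdot\omega\ge-C,
\end{equation}
with $C$ independent of $r$, $\eta$ and $L$. For $r>2\pi c_1(L)\cdot\omega+1$ and generic $\eta$, the moduli space $\M(c)$ is a closed oriented manifold. It lies in the space of gauge classes of irreducible configurations, which has the weak homotopy type of $\C P^\infty$. Its homology class there is an integer $\SW(c)$, the invariant in the chamber $r\gg0$. We use only this chamber, and call $c$ \emph{basic} if $\SW(c)\ne0$. A basic class has $d(c)\ge0$.

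\begin{proposition}\label{prop:basic}
\begin{enumerate}
\item[(a)] If $c$ is characteristic and $d(c)\ge0$, then $c$ or $-c$ is basic.
\item[(b)] Let $\beta$ be the class of an embedded sphere with $\beta^2<0$. If $c$ is basic and $c\cdot\beta\ge-\beta^2$, then $c+2\beta$ is basic.
\item[(c)] Given a compact subset of the forward cone and a constant $C'$, only finitely many basic classes satisfy $c\cdot h\le C'$ for some $h$ in that subset.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) follows from the wall crossing formula \cite{KM} and conjugation symmetry: the invariant of $c$ in the other chamber is $\pm\SW(-c)$, and it differs from $\SW(c)$ by $\pm1$. Part (b) is the relation of Fintushel and Stern \cite{FS}; for its formulation when $b^+=1$ see \cite[Theorem 1.3 and Remark 1.5]{OS}. If (c) failed, a limit of normalized basic classes would give $u\neq0$ with $u^2\ge0$ and $u\cdot h\le0$ for some forward $h$. By \eqref{eq:abelian} also $u\cdot\omega\ge0$. This is impossible when $b^+=1$.
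\end{proof}

\subsection{Some lattice theory}
We will use the following theorem.

\begin{proposition}[Elkies \cite{El}]\label{prop:elkies}
If a negative definite unimodular lattice of rank $l$ is not generated by vectors of square $-1$, then it has a characteristic vector of square at least $8-l$.
\end{proposition}

With its orientation reversed, $\CP\#2\CPb$ is diffeomorphic to $(S^2\times S^2)\#\CP$. Its lattice is then $\Z^3$ with the quadratic form $2xy+z^2$, where $(x,y,z)$ stands for
\begin{equation}\label{eq:basis}
x(H-E_1)+y(E_2-H)+z(H-E_1-E_2).
\end{equation}
Two vectors are \emph{equivalent} if an isometry takes one to the other.

\begin{lemma}\label{lem:lattice}
Let $\alpha$ be a vector of square $n>0$ in this lattice.
\begin{enumerate}
\item[(a)] If $\alpha$ has an isotropic dual, then $n$ determines $\alpha$ up to equivalence.
\item[(b)] If $\alpha$ has no isotropic dual and $n\le10$, then either $\alpha$ is characteristic and $n=9$, or $\alpha$ is equivalent to one of
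\[(0,0,1),\quad(0,0,2),\quad(0,2,2),\quad(2,2,0),\quad(0,3,3).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be primitive and isotropic, and choose $g$ with $f\cdot g=1$. The orthogonal complement of $f$ and $g$ is generated by a vector of square $1$. Adding this vector to $g$ if necessary, and then a multiple of $f$, we arrange that $g^2=0$. Thus $f$ is equivalent to $(0,1,0)$, and we may assume that $\alpha=(x,y,z)$ with $x=\alpha\cdot f$. The maps
\[(x,y,z)\mapsto(x,y-2z-2x,z+2x),\quad (x,y,-z),\quad(-x,-y,z)\]
are isometries. Using them, we arrange that $0\le z\le x$ if $x\ne0$, and that $0\le y\le z$ if $x=0$. For $x=1$ this proves (a).

For (b), choose $f$ with $|\alpha\cdot f|$ minimal. If $x=0$, then $z\le3$ and $y\ne1$. Apart from the listed vectors this leaves $(0,0,3)$ and $(0,2,3)$, which are characteristic. If $x\ge2$, then $|y|\ge x$ by minimality, and $n>0$ forces $y\ge x$. This leaves $(2,2,0)$ and the characteristic vector $(2,2,1)$.
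\end{proof}

\section{Monopoles with two spinors and extremal basic classes}\label{sec:pairs}

\subsection{An inequality for pairs}
Throughout this section $M$ is as in Section~\ref{sec:sw}.

\begin{theorem}\label{thm:pair}
Let $a,b$ be basic classes, let $\xi=(a-b)/2$ and let $v\in H^2(M;\Z)$. Suppose that every other ordered pair $(a',b')$ of basic classes with $a'+b'=a+b$ satisfies
\[(\xi'+v)^2<(\xi+v)^2,\qquad\text{where }\xi'=(a'-b')/2.\]
Then $d(a)+d(b)\le\xi\cdot(\xi+v)$.
\end{theorem}

Put
\[D=d(a)+d(b),\qquad N=D-\xi\cdot(\xi+v).\]
We assume that $N\ge1$, and reach a contradiction at the end of Section~\ref{sec:contrib}.

Choose \spinc{} structures $W_1,W_2$ with $c_1(W_2^+)-c_1(W_1^+)=2v$, and line bundles $L_1,L_2$ such that $W_1\otimes L_1$ and $W_2\otimes L_2$ have classes $a$ and $b$. Then $c_1(L_1)-c_1(L_2)=\xi+v$. Let $k_0=c_2(L_1\oplus L_2)$. For $k\le k_0$ let $\E_k$ be the rank two bundle with determinant $L_1\otimes L_2$ and $c_2=k$. We call $k$ the \emph{level}.

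A \emph{configuration} consists of a connection $A$ on some $\E=\E_k$ and a pair $\Phi=(\Phi_1,\Phi_2)$ of sections of $W_1^+\otimes\E$ and $W_2^+\otimes\E$, all of Sobolev class $L^8_1$. We require $\det A$ to be in Coulomb gauge relative to a fixed connection, and we identify configurations under gauge transformations of determinant one. We study \eqref{eq:sw} with $\mu(\Phi)=\mu(\Phi_1)+\mu(\Phi_2)$. Inequality \eqref{eq:energy} still holds.

The torus $T=(S^1\times S^1)/\pm1$ acts by $\Phi\mapsto(t_1\Phi_1,t_2\Phi_2)$. The characters $\delta=t_1t_2$ and $\chi=t_1t_2^{-1}$ form a basis of its character group. Since $H^1(M)=0$, dividing by the diagonal circle gives the usual quotient by all unitary gauge transformations. On that quotient the index of the equations at level $k_0$ is
\begin{equation}\label{eq:index}
2\bigl(d(a)+d(b)+d(a+2v)+d(b-2v)+4\bigr)-2(\xi+v)^2-8=2D+2N.
\end{equation}
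Lowering the level by one lowers the index of the curvature equation by $8$ and raises the real index of each Dirac operator by $2$. The total index therefore drops by $4$.

A configuration is \emph{split} if $\E=L_1'\oplus L_2'$ is an orthogonal sum of parallel line bundles and each $\Phi_i$ is a nonzero section of $W_i^+\otimes L_i'$. A split solution is a pair of Seiberg--Witten solutions. Their classes satisfy $a'+b'=a+b$, and the condition $k\le k_0$ reads
\begin{equation}\label{eq:level}
(\xi'+v)^2\ge(\xi+v)^2.
\end{equation}
By \eqref{eq:abelian}, both $a'\cdot\omega$ and $b'\cdot\omega$ are bounded below independently of $r$. Their sum is fixed, so they are also bounded above. Hence, for large $r$, all moduli spaces $\M(a')$ and $\M(b')$ that occur in split solutions lie in the chamber defining $\SW$.

\subsection{A gap in the size of the spinor}
With two spinors, $\mu(\Phi)$ can vanish while $\Phi\neq0$, so the usual bound on $\Phi$ is not available. For large $r$ we can still separate off a bounded set of solutions. Below, $\wedge$ is the exterior product on the factor $\E$.

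\begin{lemma}\label{lem:algebra}
There are $\e_0,C_1>0$ with the following property. If at some point $\zeta\in\Lambda^+$ and $|\mu(\Phi)+\zeta\otimes1|<\e_0|\zeta|$, then $|\Phi|^2<C_1|\zeta|$ and $\Phi_1\wedge\Phi_2\ne0$ there.
\end{lemma}
\begin{proof}
By scaling assume that $|\zeta|=1$. Split each $W_i^+$ into the eigenlines of $\rho(\zeta)$. Then $\Phi$ becomes a pair of $2\times2$ matrices $Q_\pm$, whose $i$-th columns are the two components of $\Phi_i$. Up to normalizing constants, the components of $\mu(\Phi)+\zeta\otimes 1$ are
\[Q_+Q_+^*-Q_-Q_-^*+1\qquad\text{and}\qquad Q_-Q_+^*.\]
If the first is small, then $Q_-$ is invertible with bounded inverse. The second then bounds $Q_+$, and the first bounds $Q_-$.
\end{proof}

\begin{proposition}\label{prop:gap}
There is a constant $C_0$ such that the following hold for all large $r$, at all levels. Every split solution has $\|\Phi\|^2<C_0r$. No solution has $\|\Phi\|^2=C_0r$. If a solution has $\|\Phi\|^2\le C_0r$, then $\Phi_1\wedge\Phi_2\not\equiv0$.
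\end{proposition}
\begin{proof}
Take $C_0>2C_1\max|\omega|$ so large that the first statement follows from \eqref{eq:abelian}. Suppose that $\|\Phi\|^2\le C_0r$. By \eqref{eq:energy},
\begin{equation}\label{eq:small}
\|\nabla_A\Phi\|^2+\|\mu(\Phi)+r\omega\otimes1\|^2\le C_2r.
\end{equation}
For large $r$ this is less than $\e_0^2r^2$. So Lemma~\ref{lem:algebra} applies at some point with $\zeta=r\omega$, which proves the last statement.

Now suppose that $\|\Phi\|^2=C_0r$, and let $\Omega=\{|\Phi|^2\ge C_0r/2\}$. Then $\int_\Omega|\Phi|^2\ge C_0r/2$. The Kato and Sobolev inequalities and \eqref{eq:small} give $\int|\Phi|^4\le C_3r^2$. By the Cauchy--Schwarz inequality, the measure of $\Omega$ has a positive lower bound independent of $r$. The zero set of $\omega$ has measure zero by unique continuation, so $\int_\Omega|\omega|^2$ also has such a lower bound. On $\Omega$ we have $|\mu(\Phi)+r\omega\otimes1|\ge\e_0r|\omega|$ by Lemma~\ref{lem:algebra}. For large $r$ this contradicts \eqref{eq:small}.
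\end{proof}

We fix a large $r$. We then fix $\eta$ so that all Seiberg--Witten moduli spaces, defined using either $W_1$ or $W_2$, are regular. Let $\M$ be the set of solutions, at all levels $k\le k_0$, with $\|\Phi\|^2<C_0r$.

\subsection{Observables and compactness}
We regard a tuple $\gamma=(x_0,\ldots,x_j)\in M^{j+1}$, $j\ge0$, as a broken minimal geodesic. This makes sense when no point lies in the cut locus of the preceding one, which is an open condition of full measure. Let
\[\Phi_i(\gamma)\in (W_i^+)_{x_0}\otimes\E_{x_j}\]
be obtained from $\Phi_i(x_0)$ by parallel transport of the factor $\E$ along $\gamma$.

\begin{definition}
An \emph{observable} is the integral over $M^{j+1}$ of a continuous kernel paired with either $\langle\Phi_i(\gamma),\Phi_l(x_j)\rangle_\E$ or $\Phi_1(\gamma)\wedge\Phi_2(x_j)$. We let $\CC$ be the set of configurations, at all levels $k\le k_0$, for which some observable of the second kind is nonzero.
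\end{definition}

We use a countable dense set of kernels, including those that give $\|\Phi_1\|^2$ and $\|\Phi_2\|^2$. Observables separate the points of $\CC$. Indeed, for a configuration in $\CC$ the components of the $\Phi_i(\gamma)$ span every fiber of $\E$, and the observables determine their inner products. Two configurations with the same observables are therefore related by a parallel unitary isomorphism preserving $\Phi$. Its determinant is constant by the Coulomb condition, and equals $1$ by the observables of the second kind. We give $\CC$ the metrizable topology induced by the observables. By Proposition~\ref{prop:gap}, $\M\subset\CC$.

Let $m_1,m_2,\ldots$ be the observables of the first kind with $(i,l)=(1,2)$, and put
\[\nu=\sum_j 2^{-j}\min(1,|m_j|^2).\]
If $\nu=0$, then the transported values of $\Phi_1$ and $\Phi_2$ span orthogonal parallel subbundles. Thus $\nu$ vanishes exactly on the split configurations. The $m_j$ have weight $\chi$ and the observables of the second kind have weight $\delta$, so $T$ acts freely on $\{\nu>0\}$.

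We will add \emph{perturbation terms} to the right hand sides of \eqref{eq:sw}. For a bounded measurable kernel $\kappa$ and $j\ge1$, consider
\begin{equation}\label{eq:term}
x\longmapsto\int_{M^j}\kappa(\gamma)\Phi_l(\gamma)\,dx_0\cdots dx_{j-1},\qquad\gamma=(x_0,\ldots,x_{j-1},x).
\end{equation}
Depending on the type of $\kappa$, this is a section of $W_i^-\otimes\E$ or of $\E$. Sections of the first type perturb the Dirac equations. Two sections $s,s'$ of the second type and a bounded self-dual form $\tau$ give a term $\tau\otimes(ss'^*+s's^*)$ in the curvature equation. We allow \eqref{eq:term} to be multiplied by a monomial in the observables and their conjugates. We also allow the terms $\tau(x)\otimes\int\Phi_l(y,x)\Phi_l(y,x)^*dy$, with the spinor indices contracted.

Each term is bounded in $L^\infty$ by a polynomial in $\|\Phi\|$, uniformly in $A$. It depends smoothly on $(A,\Phi)\in C^0$, so it changes the linearized equations by a compact operator. The same holds for infinite sums whose coefficients decay rapidly enough.

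\begin{lemma}\label{lem:compact}
Consider a sequence of solutions of perturbed equations, with $\|\Phi\|$ bounded and with convergent perturbations. Pass to a subsequence of constant level $k$. Along a further subsequence, all observables converge to those of a solution of the limiting equations, of level at most $k$. If its level is $k$, the convergence is in $L^8_1$ up to gauge.
\end{lemma}
\begin{proof}
The perturbation terms are uniformly bounded, so $|D_A\Phi|\le C$ and $\langle iF_A^+,\mu(\Phi)\rangle\ge-C$ pointwise. Apply the integrated Weitzenb\"ock formula to $|\Phi|^q\Phi$. The terms $|d|\Phi|^q|^2|\Phi|^2$ on the two sides cancel, and we obtain
\[\int|\Phi|^{2q}|\nabla_A\Phi|^2\le C_q\int|\Phi|^{2q}(1+|\Phi|^2).\]
Taking $q=0,1,3$ in turn and using the Sobolev inequality bounds $\Phi$ in $L^{16}$. Hence $F_A^+$ is bounded in $L^8$ and $\det A$ is bounded in $L^8_1$. The Chern--Weil identity
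\begin{equation}\label{eq:cw}
\|F_A\|^2=2\|F_A^+\|^2+8\pi^2k-4\pi^2c_1(\E)^2
\end{equation}
bounds $\|F_A\|$ and shows that only finitely many levels occur.

We now apply Uhlenbeck's theorems, as in \cite[Section 3]{Kr}. By \cite{Uh1} and elliptic estimates, a subsequence converges up to gauge, weakly in $L^8_1$ and hence uniformly, on compact subsets of the complement of a finite set. Almost every broken geodesic misses this set, and $\Phi$ is bounded in $L^{16}$. So the observables converge, and the perturbation terms converge almost everywhere and boundedly. The limit therefore solves the equations, and the local convergence is strong. The limit has finite energy, so it extends over the finite set \cite{Uh2}. The extension is of class $L^8_1$ because $F_A^+$ and $D_A\Phi$ lie in $L^8$.

Finally, $\|F_A^+\|$ converges to the corresponding norm of the limit. By \eqref{eq:cw}, the level cannot increase, and it stays the same only if no curvature concentrates.
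\end{proof}

In particular, $\M$ is compact by Proposition~\ref{prop:gap}. Along split solutions the connections are abelian and no curvature concentrates. The split solutions therefore form a finite disjoint union of compact sets $Z(a',b')$, with
\[Z(a',b')/T=\M(a')\times\M(b').\]

\subsection{A degree}
Let $\mathcal P$ be the Banach space of pairs $(\kappa,\tau)$, where $\kappa(y,x)\in\Hom((W_1^+)_y,(W_1^-)_x)$ and $\tau(x)\in\Lambda^+_x$ are bounded and measurable. An element of $\mathcal P$ adds the terms
\begin{equation}\label{eq:P}
\int\kappa(y,x)\Phi_1(y,x)\,dy\qquad\text{and}\qquad\tau(x)\otimes\int\Phi_1(y,x)\Phi_1(y,x)^*dy
\end{equation}
to the first Dirac equation and to the curvature equation. For a split configuration, these terms perturb the Seiberg--Witten equations on $L_1'$ and leave those on $L_2'$ unchanged.

Let $P$ be an oriented finite dimensional vector space with a linear map to $\mathcal P$. A \emph{solution} in $P\times\CC$ is a parameter together with a solution of the equations it defines. Call a subset of $P\times\CC$ \emph{bounded} if the parameter and $\|\Phi\|$ are bounded on it, and some finite tuple of observables of the second kind is bounded away from zero. Every compact set has a bounded neighborhood. By Lemma~\ref{lem:compact}, the solutions in a closed bounded set form a compact set.

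\begin{proposition}\label{prop:degree}
Let $\U\subset P\times\{\nu>0\}$ be open and $T$--invariant. Let $\psi\colon\U\to P\times\R$ be continuous and invariant, and suppose that the solutions with $\psi=0$ form a compact set. There is an integer $\deg(\U,\psi)$ which vanishes if this set is empty and is additive over disjoint open pieces. It is unchanged by shrinking $\U$ around this set, and by homotopies of $\psi$ for which the set remains compact.
\end{proposition}
\begin{proof}
Choose a closed, bounded, invariant neighborhood $B\subset\U$ of the zero set. On the compact set of solutions in $B$, approximate $\psi$ by an invariant polynomial in the parameter, the observables and their conjugates. This is possible by the Stone--Weierstrass theorem and averaging. Add one more equation, $\theta=0$, where $\theta$ is an equivariant map to the representation
\[\delta^{\oplus D}\oplus\chi^{\oplus(N-1)}.\]
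Initially $\theta$ is identically zero. By \eqref{eq:index}, the index of the whole system modulo $T$ at level $k_0$ is
\[\dim P+(2D+2N-1)-(\dim P+1)-2D-2(N-1)=0.\]
At lower levels it is at most $-4$.

We now perturb equivariantly. In \eqref{eq:sw} we use the perturbation terms built from a countable dense set of continuous kernels and forms. To $\psi$ and $\theta$ we add monomials in the observables and their conjugates. At a point of $\{\nu>0\}$ there is a nonvanishing monomial of any prescribed weight, so every term can be made equivariant while changing its value there only by a nonzero factor. The components of the $\Phi_l(\gamma)$ span each fiber of $\E$, so no nonzero section of class $L^{8/7}$ is orthogonal to all the terms. Hence the values of the equivariant perturbations span a dense subspace of the target.

Form a separable Banach space of sums of these perturbations with rapidly decaying coefficients. By Lemma~\ref{lem:compact}, a small perturbation has no zeros on $\partial B$. By the Sard--Smale theorem, a generic small perturbation makes the zero set regular at every level. There are then no zeros below level $k_0$. By Lemma~\ref{lem:compact} again, the zeros form finitely many $T$--orbits. The determinant line of the linearized equations is orientable \cite{Don}. We fix an orientation and define $\deg(\U,\psi)$ as the signed number of orbits.

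In a one parameter family the lower levels still have negative index. The same argument thus gives a compact oriented cobordism between any two such counts. This proves independence of the choices and the stated properties.
\end{proof}

Let $P=0$. Choose disjoint invariant neighborhoods $\U(a',b')$ of the sets $Z(a',b')$ inside $\{\|\Phi\|^2<C_0r\}$. For small $\e>0$ they contain $\M\cap\{\nu\le\e\}$. Define
\[n(a',b')=\deg\bigl(\U(a',b')\cap\{\nu>0\},\,\nu-\e\bigr).\]
This does not depend on the neighborhood or on the small number $\e$. On the set $\{\|\Phi\|^2<C_0r,\ \nu>0\}$ we can increase $\e$ past the maximum of $\nu$, because $\M$ is compact. Therefore
\begin{equation}\label{eq:sum}
\sum_{(a',b')}n(a',b')=0.
\end{equation}

\subsection{Contributions of split solutions}\label{sec:contrib}

\begin{lemma}\label{lem:top}
We have $n(a,b)=\pm\binom{D}{d(a)}\SW(a)\SW(b)$.
\end{lemma}
\begin{proof}
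The set $Z(a,b)$ has level $k_0$. By Lemma~\ref{lem:compact}, solutions near it also have level $k_0$ and are close to it in $L^8_1$. So $n(a,b)$ is the degree of an ordinary Fredholm problem, and we may compute it with local finite dimensional models.

The character $\delta$ defines a line bundle over $\M(a)\times\M(b)$. Up to duality it is the fiber of $L_1\otimes L_2$ at a base point, so its Chern class is $\pm(U_1+U_2)$, where $U_1,U_2$ are the usual classes of degree two on the factors. Choose the first $D$ components of $\theta$ to vanish transversely on $\M(a)\times\M(b)$. The signed number of their common zeros is
\[\pm\langle(U_1+U_2)^D,[\M(a)\times\M(b)]\rangle=\pm\binom{D}{d(a)}\SW(a)\SW(b).\]

At each such zero the stabilizer is the circle $\ker\delta$. Linearize the equations together with these $D$ components. On the part fixed by the circle the linearization is an isomorphism. The remaining part consists of the off-diagonal entries of the connection, the $L_2$--component of $\Phi_1$ and the $L_1$--component of $\Phi_2$. The circle acts on these by $\chi^{\pm1}$. For the complex structure in which it acts by $\chi$, the linearization is complex linear, and it has index $N$ by \eqref{eq:index}.

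The local model is thus an equivariant map $\C^{N+l}\to\C^l$ for some $l\ge0$, with scalar circle actions. Since $\nu$ vanishes only at the origin, a linear homotopy replaces it by the norm. Including the last $N-1$ components of $\theta$, the local count is the Euler number of $\mathcal O(1)^{\oplus(N+l-1)}$ over $\C P^{N+l-1}$, which is $1$. The orientation used here differs from the fixed one by an overall sign, because the space of split configurations on $L_1\oplus L_2$ is connected.
\end{proof}

The other sets $Z(a',b')$ may lie at lower levels, where we have no local model. The next argument does not require one.

\begin{lemma}\label{lem:vanish}
If $\SW(a')=0$ or $\SW(b')=0$, then $n(a',b')=0$.
\end{lemma}
\begin{proof}
We treat the case $\SW(a')=0$. For the other case, use $\Phi_2$ in \eqref{eq:P}.

\emph{Step 1.} The cycle $\M(a')$ bounds a finite singular chain in the space of gauge classes of smooth irreducible configurations $(A,\phi)$ on $L_1'$. Every such configuration solves the Seiberg--Witten equations perturbed by
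\[\kappa(y,x)=\frac{(D_A\phi)(x)\otimes\phi(y,x)^*}{\|\phi\|^2},\qquad
\tau=\frac{iF_A^+-\mu(\phi)-r\omega-\eta}{\|\phi\|^2}.\]
This element of $\mathcal P$ is gauge invariant, depends continuously on $(A,\phi)$, and vanishes on $\M(a')$. So the chain lifts to the space of irreducible solutions parametrized by $\mathcal P$.

The same formulas show that the terms \eqref{eq:P} take arbitrary bounded values. Hence the parametrized linearization is surjective. By compactness, it is surjective along the chain already on a finite dimensional subspace $P_0\subset\mathcal P$. Approximate the parameter along the chain uniformly by a map with finite dimensional span that still vanishes on $\M(a')$. Then correct the error by the implicit function theorem, varying the configuration and the parameter in the direction of $P_0$.

We obtain a finite dimensional subspace $P\subset\mathcal P$ such that $\M(a')$ is null-homologous in the oriented manifold $\mathcal N$ of regular irreducible solutions of class $a'$ parametrized by $P$. If $\pi$ denotes the projection to $P$, then $\M(a')=\pi^{-1}(0)\subset\mathcal N$.

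\emph{Step 2.} Let $K\subset\mathcal N$ be a compact submanifold of codimension zero whose interior contains the chain. The pull-back of the orientation class under $\pi\colon(K,\partial K)\to(P,P\setminus0)$ is Poincar\'e dual to $\M(a')$, so it vanishes. By Serre's finiteness theorem, stable cohomotopy and cohomology agree rationally. Hence the stable cohomotopy class of $\pi$ is killed by an integer $\ell\ge1$. Put $K'=K\times D^2\times D^j$ and
\[\psi_0\colon K'\to P\times\C\times\R^j,\qquad \psi_0=(\pi,z^\ell,u),\]
where $z\in D^2$ and $u\in D^j$. For large $j$ we are in the stable range, and the class of $\psi_0$ is zero. So there is a nowhere vanishing continuous map $\psi_1$ on $K'$ that agrees with $\psi_0$ on $\partial K'$.

\emph{Step 3.} We return to rank two. Modulo $T$, the set $\operatorname{int}K\times\M(b')$ is open in the set of split solutions in $P\times\CC$, because convergence of split solutions is convergence in $L^8_1$. Choose a bounded invariant open set $\U\subset P\times\CC$ whose split solutions are exactly these, and whose closure contains only the split solutions in $K\times\M(b')$. Treat $z$ and $u$ as further parameters that do not enter the equations, and put $\U'=\U\times\operatorname{int}(D^2\times D^j)$.

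The formula for $\psi_0$ makes sense on the closure of $\U'$. Extend $\psi_1$ invariantly to this closure by the Tietze theorem, and let $\psi_t=(1-t)\psi_0+t\psi_1$. No $\psi_t$ vanishes at a split solution on $\partial\U'$, and $\psi_1$ vanishes at no split solution in the closure. By compactness, both statements remain true for solutions with $\nu\le\e$ if $\e$ is small. Therefore
\[\deg\bigl(\U'\cap\{\nu>0\},(\psi_t,\nu-\e)\bigr)\]
is defined, is independent of $t$, and vanishes for $t=1$. For $t=0$ the equation $\pi=0$ sets the parameter to zero, and the degree is $\pm\ell\,n(a',b')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
By \eqref{eq:level} and the hypothesis, every pair other than $(a,b)$ in \eqref{eq:sum} contains a class that is not basic. By Lemma~\ref{lem:vanish} the sum reduces to $n(a,b)$, which is nonzero by Lemma~\ref{lem:top}. This contradiction shows that $N\le0$.
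\end{proof}

\subsection{Extremal basic classes}
For $h$ in the forward cone, let $\F_h$ be the set of basic classes at which $c\cdot h$ is minimal. It is finite and nonempty by Proposition~\ref{prop:basic}. By its \emph{vertices} and \emph{edges} we mean those of its convex hull.

\begin{proposition}\label{prop:extremal}
Every vertex $c$ of $\F_h$ has $d(c)=0$. The two ends of any edge differ by $2w$, where $w\in H^2(M;\Z)$, $w^2=-1$ and $w\cdot h=0$.
\end{proposition}
\begin{proof}
If $a,b\in\F_h$ and two basic classes have sum $a+b$, then both lie in $\F_h$. Moreover, they lie in every face that contains $(a+b)/2$. For a vertex $c$, the pair $(c,c)$ is thus the only one with sum $2c$. Theorem~\ref{thm:pair} gives $2d(c)\le0$.

Now take an edge starting at $c$, and let $c'$ be the next basic class along it. Write $c'-c=2kw$ with $w$ primitive and $k\ge1$. Since $w\cdot h=0$, we have $w^2<0$. The only pairs with sum $c+c'$ are $(c',c)$ and $(c,c')$. Choose $v$ with $v\cdot w=1$. Theorem~\ref{thm:pair} applies to $(c',c)$ and gives
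\[0\le d(c')\le k^2w^2+k.\]
Hence $k=1$, $w^2=-1$ and $d(c')=0$. The function $d$ is strictly concave on the line through $c$ and $c'$, so it is negative beyond $c'$. Thus $c'$ is the other end of the edge.
\end{proof}

\section{Immersed spheres and isotropic duals}\label{sec:spheres}

\subsection{Immersed spheres and four--manifolds with $b^+=1$}\label{sec:construct}
Let $X$ be a closed, connected, oriented smooth four--manifold with $H_1(X;\Z)=0$, $b^+=2$ and $b^-=1$. Suppose that a class $\alpha$ of square $n$ is represented by an immersed sphere with $p$ positive and $q$ negative double points. Assume that
\[m:=n-4p\ge11.\]
Blow up all the double points and $m$ further points of the sphere. Denote the exceptional classes by $e_1^+,\ldots,e_p^+$, by $e_1^-,\ldots,e_q^-$ and by $e_1,\ldots,e_m$, respectively. The strict transform is an embedded sphere in the class
\[S=\alpha-2\sum_i e_i^+-\sum_j e_j,\qquad S^2=0.\]
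Replace its neighborhood $S^2\times D^2$ by $D^3\times S^1$, and call the result $M$. Since $S\cdot e_1=1$, we have
\[H_1(M)=0,\qquad H_2(M)=S^\perp/\Z S,\qquad b^+(M)=1,\qquad\sigma=1-p-q-m.\]

We call the classes $e_i-e_j$, $i\ne j$, \emph{roots}. Each of the classes
\begin{equation}\label{eq:spheres}
e_i-e_j,\qquad e_i^+-e_1-e_2,\qquad e_i^-+e_1-e_2
\end{equation}
is represented by an embedded sphere in $M$. To see this, note that the exceptional spheres $e_j$, $e_i^+$ and $e_i^-$ meet the strict transform in one point, in two points of equal sign, and in two points of opposite signs. Tubes along disjoint arcs in the strict transform join the exceptional spheres in question into one sphere and remove these intersections. The classes \eqref{eq:spheres} have squares $-2$, $-3$ and $-3$, and none of them is orthogonal to all roots.

Finally, let $V$ be the orthogonal complement of $\alpha$ in $H_2(X;\R)$. We regard it as a rational plane of signature $(1,1)$ in $H_2(M;\R)$. It is orthogonal to the classes \eqref{eq:spheres}.

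\subsection{Classes of square $-1$}

\begin{lemma}\label{lem:dual}
Let $h\in V$ be nonzero with $h^2\ge0$. Suppose that $w\in H_2(M)$ satisfies $w^2=-1$ and $w\cdot h=0$, and that $w$ is not orthogonal to all roots. Then $\alpha$ has an isotropic dual.
\end{lemma}
\begin{proof}
Permutations of $e_1,\ldots,e_m$ act on $H_2(M)$ by isometries. They preserve $h^\perp$, on which the form is negative semidefinite. If $w'$ is the image of $w$ under a permutation, then $w'-w$ is a combination of roots. The Cauchy--Schwarz inequality gives
\[-(w'-w)^2=2+2\,w\cdot w'\le4.\]
Equality means that $w+w'$ lies in the radical of $h^\perp$. It holds for at most one vector $w'$, because the roots span a definite lattice.

Lift $w$ to $S^\perp$ and consider its coefficients at $e_1,\ldots,e_m$. They are not all equal. Applying the inequality to transpositions shows that they take two consecutive values. If each value occurred at least twice, exchanging two coefficients of one value with two of the other would give several vectors $w'$ with equality. So one of the values occurs only once. After a change of sign, a permutation and the addition of a multiple of $S$, we have
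\[w=f+\sum_i a_ie_i^++\sum_i b_ie_i^--e_1,\qquad f\in H_2(X).\]
The vectors $w_j=w+e_1-e_j$, $1\le j\le m$, have square $-1$ and are pairwise orthogonal. Bessel's inequality in $h^\perp$, applied to $e_i^+-e_1-e_2$ and to $e_i^-$, gives
\[(m-2)a_i^2\le3,\qquad mb_i^2\le1.\]
Hence $w=f-e_1$. The conditions $w^2=-1$ and $w\cdot S=0$ now say that $f^2=0$ and $f\cdot\alpha=1$.
\end{proof}

\begin{lemma}\label{lem:spacelike}
Suppose that $\alpha$ has no isotropic dual, and let $h\in V$ lie in the forward cone. If $c$ is a vertex of $\F_h$, then its orthogonal projection $c_V$ to $V$ satisfies $c_V^2\le 9-m$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:extremal} and Lemma~\ref{lem:dual}, all edges of $\F_h$ are orthogonal to the roots. Hence so is the difference of any two elements of $\F_h$. Let $\beta$ be one of the classes \eqref{eq:spheres}. If $|c\cdot\beta|\ge-\beta^2$, then one of $c\pm2\beta$ is basic by Proposition~\ref{prop:basic}(b). It lies in $\F_h$ because $\beta\cdot h=0$, which is a contradiction. Thus $|c\cdot\beta|<-\beta^2$.

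Since $c$ is characteristic, it follows that $c$ is orthogonal to the roots and has product $\pm1$ with the other classes \eqref{eq:spheres}. So $c$ has a lift of the form
\[u+\sum_i\pm e_i^++\sum_i\pm e_i^-,\qquad u\in H_2(X).\]
The equality $d(c)=0$ reads $u^2-p-q=\sigma+8$, that is, $u^2=9-m$. Therefore $c_V^2=u^2-(u\cdot\alpha)^2/n\le9-m$.
\end{proof}

\subsection{The bound on double points}

\begin{theorem}\label{thm:immersed}
Let $Y$ be a closed, connected, oriented smooth four--manifold with $H_1(Y;\Z)=0$, $b^+(Y)=1$ and $b^-(Y)=2$. Suppose that $\alpha$ is represented by an immersed sphere with $p$ negative double points. If $\alpha^2<-4p-10$, then $\alpha$ has an isotropic dual.
\end{theorem}
\begin{proof}
Let $X$ be $Y$ with the opposite orientation. The double points change sign, so we are in the situation of Section~\ref{sec:construct}. Suppose that $\alpha$ has no isotropic dual. Parametrize the forward vectors of square one in $V$ as
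\[h(s)=e^sf_++e^{-s}f_-,\qquad f_\pm^2=0,\quad f_+\cdot f_-=\tfrac12.\]
The derivative $h'(s)$ has square $-1$ and is orthogonal to $h(s)$. Put
\[\varphi(s)=\min\{c\cdot h(s):c\text{ is basic}\}.\]

We first show that $\varphi$ tends to $+\infty$ at one end of the line. For a vertex $c$ of $\F_{h(s)}$, Lemma~\ref{lem:spacelike} gives
\[(c\cdot h(s))^2-(c\cdot h'(s))^2=c_V^2\le-2,\]
so $|c\cdot h'(s)|\ge\sqrt2$. Adjacent vertices differ by $2w$ as in Proposition~\ref{prop:extremal}, and $|w\cdot h'(s)|\le1$ because $h(s)^\perp$ is negative definite. Since $2<2\sqrt2$, the number $c\cdot h'(s)$ has the same sign at adjacent vertices, and hence on all of $\F_{h(s)}$.

By Proposition~\ref{prop:basic}(c), $\varphi$ is locally the minimum of finitely many smooth functions, and $\F_{h(t)}\subset\F_{h(s)}$ for $t$ near $s$. So the sign does not depend on $s$. All one-sided derivatives of $\varphi$ have this sign, and their absolute value is at least $\sqrt2$. Exchanging $f_+$ and $f_-$ if necessary, we conclude that $\varphi(s)\to+\infty$ as $s\to+\infty$.

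On the other hand, Proposition~\ref{prop:basic}(a) gives
\begin{equation}\label{eq:upper}
\varphi(s)\le|c\cdot h(s)|\quad\text{for every characteristic $c$ with $c^2\ge\sigma+8$}.
\end{equation}
We distinguish two cases.

Suppose that $V$ contains no nonzero rational isotropic vector. By Pell's equation, the lattice $V\cap H_2(M)$ has an isometry of infinite order. A suitable power $g$ of it satisfies $gh(s)=h(s+s_0)$ with $s_0>0$ and acts trivially on the discriminant group. Then $g$ extends to $H_2(M)$ by the identity on $V^\perp$. For any $c$ as in \eqref{eq:upper} we obtain
\[\varphi(js_0)\le|g^jc\cdot h(js_0)|=|c\cdot h(0)|\qquad\text{for all }j\ge0,\]
which is a contradiction.

Otherwise both isotropic lines of $V$ are rational. Let $f_0\in H_2(M)$ be a primitive vector on the line through $f_+$. Write $H_2(M)=\Lambda_0\oplus\Lambda$ as an orthogonal sum, where $\Lambda_0$ is unimodular of rank two and contains $f_0$. Then $\Lambda$ is negative definite and unimodular of rank $-\sigma$, and $f_0^\perp=\Z f_0\oplus\Lambda$. The roots lie in $f_0^\perp$ and have nonzero projections to $\Lambda$. By Lemma~\ref{lem:dual} with $h=f_0$, they are orthogonal to all vectors of square $-1$ in $\Lambda$. So these vectors do not generate $\Lambda$.

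By Proposition~\ref{prop:elkies}, $\Lambda$ has a characteristic vector $c_\Lambda$ of square at least $\sigma+8$. One of $0$ and $f_0$ is characteristic in $\Lambda_0$. Adding it to $c_\Lambda$ gives a class $c$ as in \eqref{eq:upper} with $c\cdot f_+=0$. Then $c\cdot h(s)\to0$ as $s\to+\infty$, which is again a contradiction.
\end{proof}

\subsection{Embedded spheres}

\begin{theorem}[Classification of negative spheres]\label{thm:main}
For a class $\alpha\in H_2(\CP\#2\CPb)$ of square $-n<0$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\alpha$ is represented by a smoothly embedded sphere.
\item[(b)] $\alpha$ has an isotropic dual, or $n\le8$, or $n=9$ and $\alpha$ is ordinary.
\item[(c)] A diffeomorphism takes $\alpha$ to $(k-1)H-kE_1$ or $(k-1)H-kE_1-E_2$ for some $k\ge1$, or to one of
\[H-E_1-E_2,\quad 2(H-E_1-E_2),\quad 2E_1,\quad 2E_1+2E_2,\quad 3E_1.\]
\end{enumerate}
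\end{theorem}
\begin{proof}
Assume (a), and suppose that $\alpha$ has no isotropic dual. Theorem~\ref{thm:immersed} gives $n\le10$, and Lemma~\ref{lem:lattice}(b) excludes $n=10$. By Kervaire and Milnor \cite{KeM}, the square of a characteristic sphere is congruent to the signature modulo $16$. This excludes characteristic classes with $n=9$, and (b) follows.

Assume (b). By Wall \cite{Wa}, every isometry of $H_2(\CP\#2\CPb)$ is induced by a diffeomorphism. The two families in (c) have the isotropic dual $E_1-H$, and together they realize every negative square. By Lemma~\ref{lem:lattice}(a) they account for all classes with an isotropic dual. In the coordinates \eqref{eq:basis}, the same lemma shows that $(0,1,1)$ is equivalent to $E_1$ and that $(1,1,0)$ is equivalent to $E_1+E_2$. So the five vectors of Lemma~\ref{lem:lattice}(b) are equivalent to the five classes in (c).

It remains to construct the spheres. By Lemma~\ref{lem:lattice}(a), the classes in the two families are equivalent to those of negative sections of Hirzebruch surfaces, blown up away from the section. The classes $E_i$ and $H-E_1-E_2$ are exceptional spheres. Twice an exceptional class is represented by a conic in the corresponding summand $\CPb$, and tubing two conics gives $2E_1+2E_2$.

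For $3E_1$, take two lines in the summand $\CPb$ carrying $E_2$ and blow up their intersection point. This gives disjoint spheres in the classes $E_2+E_1$ and $E_2-E_1$, each meeting the exceptional sphere $E_1$ once. Reverse the orientation of the second sphere and smooth the two intersection points. The result is a sphere in the class $(E_2+E_1)+E_1-(E_2-E_1)=3E_1$.
\end{proof}

\section{Examples and other obstructions}\label{sec:examples}

\subsection{Minimal numbers of double points}

\begin{example}
The class $3E_1+3E_2$ has square $-18$. It is divisible, so it has no isotropic dual. Tubing two nodal cubics represents it by a sphere with two negative double points. Since $18=4\cdot2+10$, the constant $10$ in Theorem~\ref{thm:immersed} is optimal.
\end{example}

The next family shows that the coefficient $4$ is optimal as well.

\begin{theorem}\label{thm:family}
Let $k\ge-1$ and $k\equiv\pm1\bmod8$. The least number of double points of an immersed sphere in the class $\alpha_k=kH+4E_1+(k+2)E_2$ of $\CP\#2\CPb$ is $k+3$.
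\end{theorem}
\begin{proof}
Put $y=k+4$, so that $y\equiv\pm3\bmod8$. After changing the signs of $H$ and $E_1$, the class $\alpha_k$ becomes $(2,y,2)$ in the coordinates \eqref{eq:basis}. In $S^2\times S^2$, the graph of a rational function of degree $y$ meets a generic horizontal sphere in $y$ points. Smooth one of these points and tube the result to a conic in $\CP$. This represents $(2,y,2)$ by a sphere with $y-1=k+3$ double points.

Suppose that $(2,y,2)$ has an isotropic dual $(a,b,c)$, so that
\[2ab+c^2=0,\qquad ya+2b+2c=1.\]
Then $a$ is odd, $c=2c'$, $b=2b'$ and $ab'=-c'^2$. A prime dividing $a$ and $b'$ would divide $c'$, which the second equation forbids. Hence $\pm a$ is an odd square, and $a\equiv\pm1\bmod8$. Also $b'\equiv c'\bmod2$. Therefore $1=ya+4(b'+c')\equiv\pm3\bmod8$, which is false.

Since $\alpha_k^2=-4k-20$, Theorem~\ref{thm:immersed} shows that the number $p$ of negative double points of any representing sphere satisfies $4k+20\le4p+10$. Thus $p\ge k+3$.
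\end{proof}

\subsection{Comparison with other obstructions}
The first class in this family is $\alpha_{-1}=-H+4E_1+E_2$, of square $-16$. It needs two double points. We check what the usual methods say about it.

\smallskip
\textbf{A. Characteristic and divisible classes.}
The congruence of \cite{KeM} and the bounds derived in \cite{SS} from the $10/8$ theorem require a characteristic class. Rokhlin's bound \cite{Ro} requires a divisible class. The classes $\alpha_k$ are neither.

\smallskip
\textbf{B. Adjunction inequalities.}
The manifold $\CP\#2\CPb$ has a metric of positive scalar curvature, so its small perturbation invariants vanish and their adjunction inequality says nothing. The inequalities coming from wall crossing that are collected in \cite{DL} concern classes of non-negative square.

\smallskip
\textbf{C. Locally flat spheres.}
Every primitive ordinary class in a closed simply connected four--manifold is represented by a locally flat embedded sphere \cite{LW}. This applies to all the classes in Theorem~\ref{thm:family}. So no obstruction that holds in the locally flat category can prove that theorem.

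\begin{remark}
The construction of $M$ requires a sphere, and we obtain no bound on the genus of embedded surfaces. The argument also uses $b^-(Y)=2$ to get $b^+(M)=1$, so it does not apply to three or more blow--ups.
\end{remark}

\begin{thebibliography}{KeM}

\bibitem[BL]{BL} M.~Borodzik and C.~Livingston, \emph{Semigroups, $d$--invariants and deformations of cuspidal singular points of plane curves}, arXiv preprint, 2013.

\bibitem[Don]{Don} S.~Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[Dor]{Do} J.~Dorfmeister, \emph{Minimal genus and simplified classes in rational manifolds}, New York J. Math. \textbf{28} (2022), 1172--1192.

\bibitem[DL]{DL} J.~Dorfmeister and T.-J.~Li, \emph{The minimal genus problem}, arXiv:2303.03257.

\bibitem[El]{El} N.~Elkies, \emph{A characterization of the $\Z^n$ lattice}, Math. Res. Lett. \textbf{2} (1995), 321--326.

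\bibitem[FL]{FL} P.~Feehan and T.~Leness, \emph{$PU(2)$ monopoles. I. Regularity, Uhlenbeck compactness, and transversality}, J. Differential Geom. \textbf{49} (1998), 265--410.

\bibitem[FS]{FS} R.~Fintushel and R.~Stern, \emph{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995), 145--157.

\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Curves with high self-intersection on algebraic surfaces}, Publ. Math. IH\'ES \textbf{36} (1969), 111--125.

\bibitem[KeM]{KeM} M.~Kervaire and J.~Milnor, \emph{On 2-spheres in 4-manifolds}, Proc. Nat. Acad. Sci. U.S.A. \textbf{47} (1961), 1651--1657.

\bibitem[Ki]{Ki} K.~Kikuchi, \emph{Positive 2-spheres in 4-manifolds of signature $(1,n)$}, Pacific J. Math. \textbf{160} (1993), 245--258.

\bibitem[Kr]{Kr} P.~Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. \textbf{70} (2005), 59--112.

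\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. \textbf{1} (1994), 797--808.

\bibitem[LW]{LW} R.~Lee and D.~Wilczy\'nski, \emph{Locally flat 2-spheres in simply connected 4-manifolds}, Comment. Math. Helv. \textbf{65} (1990), 388--412.

\bibitem[LL1]{LL1} B.-H.~Li and T.-J.~Li, \emph{Symplectic genus, minimal genus and diffeomorphisms}, Asian J. Math. \textbf{6} (2002), 123--144.

\bibitem[LL2]{LL2} B.-H.~Li and T.-J.~Li, \emph{Smooth minimal genera for small negative classes in $\CP\#n\CPb$ with $n\le9$}, Topology Appl. \textbf{132} (2003), 1--15.

\bibitem[OT]{OT} Ch.~Okonek and A.~Teleman, \emph{Quaternionic monopoles}, Comm. Math. Phys. \textbf{180} (1996), 363--388.

\bibitem[OS]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. \textbf{151} (2000), 93--124.

\bibitem[PT]{PT} V.~Pidstrigach and A.~Tyurin, \emph{Localisation of the Donaldson's invariants along Seiberg--Witten classes}, arXiv:dg-ga/9507004.

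\bibitem[Ro]{Ro} V.~Rokhlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971), 39--48.

\bibitem[Ru]{Ru} D.~Ruberman, \emph{The minimal genus of an embedded surface of non-negative square in a rational surface}, Turkish J. Math. \textbf{20} (1996), 129--133.

\bibitem[SS]{SS} A.~Stipsicz and Z.~Szab\'o, \emph{On the minimal genus problem in four-manifolds}, arXiv:2307.04202.

\bibitem[ST]{ST} \emph{The Seiberg--Witten simple type conjecture}, preprint, arXiv:2612.19395.

\bibitem[Uh1]{Uh1} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem[Uh2]{Uh2} K.~Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. \textbf{101} (1985), 449--457.

\bibitem[Wa]{Wa} C.~T.~C.~Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. \textbf{39} (1964), 131--140.

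\end{thebibliography}
\end{document}
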